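\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\osc}{osc}

\title[Boussinesq equations with bounded transport noise]{The stochastic Boussinesq equations with bounded transport noise: almost sure blow-up of the velocity and H\"older continuity of the temperature}
\author{Claude}
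\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Boussinesq equations on $\T^3$ with a transport noise that is only assumed to be bounded. We construct one deterministic, bounded, energy-conserving Stratonovich noise, smooth for $t<1$, under which every nonzero smooth mean-zero solution of the unforced Navier--Stokes equations almost surely blows up by time $1$, in $L^p$ for all $p>3$. For the Boussinesq system, every smooth solution almost surely blows up or has zero velocity at time $1$. Scalars behave in the opposite way. We prove the De Giorgi--Nash--Moser theorem for parabolic equations with bounded measurable transport noise: in every dimension, weak solutions are almost surely H\"older continuous, also in the presence of a divergence-free drift in $L^\infty(BMO^{-1})$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Boussinesq system with transport noise on $\T^3=\R^3/\mathbb Z^3$,
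\begin{equation}\label{e.B}
\begin{split}
du&=\big(\Delta u-\cP(u\cdot\nabla u-\rho e_3)\big)dt+\sum_i\cP(b_i\cdot\nabla u)\circ dW^i,\qquad \dv u=0,\\
d\rho&=(\Delta\rho-u\cdot\nabla\rho)\,dt+\sum_i b_i\cdot\nabla\rho\circ dW^i .
\end{split}
\end{equation}
The unknowns are the velocity $u$ and the temperature $\rho$. The operator $\cP$ is the Leray projection, the $W^i$ are independent Brownian motions, the $b_i(t,x)$ are divergence-free vector fields, and $\circ$ denotes Stratonovich integration. For $\rho=0$ one obtains the Navier--Stokes equations. The noise does no work, so the energy balance is the deterministic one. We ask how much regularity survives when $\sum_i|b_i|^2$ is bounded and nothing more is assumed. The two unknowns give opposite answers.

For deterministic equations with bounded measurable coefficients, such a contrast is classical. Solutions of scalar equations are H\"older continuous by the theorems of De Giorgi, Nash and Moser \cite{DeG57,Nash,Moser}, and this persists with a divergence-free drift in $L^\infty(BMO^{-1})$ \cite{FV,SSSZ}. Solutions of systems can be unbounded \cite{DeG68,Mooney}.

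The theory of strong solutions for fluids with transport noise has so far used some continuity of the $b_i$. Mikulevicius and Rozovskii \cite{MR} treated the Navier--Stokes equations. Lin, Liu and Wang \cite{LLW} considered the Boussinesq equations with It\^o noise of class $W^{2,\infty}$ and data in $L^p$, $p>5$. They proved global existence with high probability when the data and the noise are small. Agresti and Veraar \cite{AVNS} obtained a small data theory in critical spaces for H\"older continuous $b_i$; see also \cite{AX,AVs}. A parallel line of work shows that noise can improve regularity. Building on the scaling limit of Galeati \cite{Gal} and Flandoli and Luo \cite{FL}, Agresti \cite{A26} recently proved that a suitable transport noise prevents blow-up of large solutions of the 3D Navier--Stokes equations with high probability; see also \cite{ABL}. Along this scaling limit the noise stays bounded while its H\"older norms diverge. Boundedness is also the condition that is invariant under the parabolic scaling.

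For scalar equations with bounded measurable transport noise, Dareiotis and Gerencs\'er \cite{DG15,DG17} proved supremum bounds, a weak Harnack inequality, and almost sure continuity at each fixed point. H\"older continuity was obtained in \cite{DdMH,HWW} for noise that does not involve the gradient. Agresti, Sauerbrey and Veraar \cite{ASV} obtained it for transport noise regular enough to generate a flow of diffeomorphisms, and they describe H\"older continuity under transport noise as a key open problem of the subject. Their method does not reach measurable $b_i$.

We prove two theorems. Theorem \ref{t.blow} gives a single bounded noise under which every nonzero smooth solution of the Navier--Stokes equations, however small, blows up with probability one. As far as we know, it is the first example of blow-up for the unforced three-dimensional equations that is caused by an energy-conserving noise. Thus the kind of noise that prevents singularities in \cite{A26} can also force them. Theorem \ref{t.holder} proves H\"older continuity for scalar equations with no regularity assumption on the coefficients. It applies to the noise of Theorem \ref{t.blow}. The blow-up therefore depends on the vector character of the equation, and roughness of the noise alone does not explain it.

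The blow-up is driven by the pressure. A noise $\sigma\cos(Nk\cdot x)$ with $\sigma\perp k$ and $N$ large acts as an eddy viscosity. It does not damp a field $\phi$ for which $\sigma\cdot\nabla\phi$ is parallel to $k$, because its action on $\phi$ is then a gradient to leading order. We show that for a generic $\phi$ one can combine such noises so that only multiples of $\phi$ and constants are left undamped. The dynamics then projects the velocity onto $\phi$. If $\phi$ is the sum of a large vortex and a small vortex of equal energy, a fixed fraction of the energy moves to the small scale, and this step can be iterated with the same intensity. Building the coefficients from the gradient of a prescribed field is in the spirit of \cite{DeG68}.

For the scalar theorem, the difficulty is that oscillation decay holds only with high probability. Moreover, nested cylinders depend on the same piece of the noise, so the failures at different scales are not independent. We assign disjoint time intervals to different scales. We also carry along the oscillation on all larger balls, as one does for nonlocal equations \cite{Sil,CV}. A failure then costs a random number of scales, and this number has exponential moments of every order, uniformly in the H\"older exponent. This is enough to control all points at once.

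Section \ref{s.pre} fixes the setting and states the results. Section \ref{s.lin} proves the H\"older estimate. Section \ref{s.eff} constructs the eddy viscosity, and Section \ref{s.blow} realizes it by a noise and proves the blow-up theorem. Sections \ref{s.eff} and \ref{s.blow} are independent of Section \ref{s.lin}.

\section{Notation and preliminaries}\label{s.pre}

\subsection{Functional setting}
We write $\|\cdot\|_p$ for the $L^p$ norm and $\langle\cdot,\cdot\rangle$ for the $L^2$ product. The space $H^1_{\rm sol}$ consists of the divergence-free fields in $H^1(\T^3)$ with zero mean. The matrix $\nabla u$ has entries $\partial_ju_i$, so that $(\nabla u)\sigma=\sigma\cdot\nabla u$. The ball of radius $R$ about the origin is $B_R$. Suprema and oscillations in space are essential ones, and $C^\gamma$ is the usual H\"older space in the variables $(t,x)$.

\subsection{Stochastic preliminaries}
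The filtration $(\cF_t)$ satisfies the usual conditions. Let $M$ be a continuous local martingale with $M_0=0$. We use the exponential inequality
\begin{equation}\label{e.exp}
\PP\big(M_t>\tfrac c2\langle M\rangle_t+y\text{ for some }t\big)\le e^{-cy},\qquad c,y>0 .
\end{equation}
We also use Lenglart's inequality with its sharp constant \cite{GS}. If $Z,Y\ge0$ are continuous and adapted, $Y$ is nondecreasing, and $Z\le Y+M$, then
\begin{equation}\label{e.leng}
\E\sup_tZ_t^\vartheta\le\frac{\vartheta^{-\vartheta}}{1-\vartheta}\,\E\sup_tY_t^\vartheta,\qquad0<\vartheta<1 .
\end{equation}

\subsection{Assumptions on the coefficients}
On an open set $D\subset\R^d$ we consider the It\^o equation
\begin{equation}\label{e.L}
d\rho=\big[\dv\big((a+S)\nabla\rho+F\big)+c\cdot\nabla\rho\big]dt+\sum_i(b_i\cdot\nabla\rho+g_i)\,dW^i .
\end{equation}

\begin{assumption}\label{a.L}
All coefficients are progressively measurable, and there are constants $\nu,K>0$ and $p>d+2$ such that the following hold.
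\begin{enumerate}
\item $|a|+|c|+(\sum_i|b_i|^2)^{1/2}\le K$, and the super-parabolic condition holds:
\[
a\xi\cdot\xi-\tfrac12\sum_i(b_i\cdot\xi)^2\ge\nu|\xi|^2,\qquad\xi\in\R^d .
\]
\item The matrix $S(t,\cdot)$ is skew-symmetric, and $\|S(t,\cdot)\|_{BMO(\R^d)}\le K$.
\item $h:=|F|+(\sum_ig_i^2)^{1/2}$ belongs almost surely to $L^p_{t,x}$.
\end{enumerate}
\end{assumption}

Only $S$ modulo constants enters the equation, and we normalize it to have zero mean on $B_3$. The term $\dv(S\nabla\rho)$ is a general divergence-free drift in $L^\infty(BMO^{-1})$.

\subsection{Definitions of solutions and main results}

\begin{definition}
Let $\tau$ be a finite stopping time. A progressively measurable $\rho$ is a solution of \eqref{e.L} on $[0,\tau]\times D$ if its paths lie in $C([0,\tau];L^2_{\rm loc}(D))\cap L^2(0,\tau;H^1_{\rm loc}(D))$ and it satisfies \eqref{e.L} when tested with functions in $C_c^\infty(D)$.
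\end{definition}

For \eqref{e.B} we only need noises that are \emph{smooth before time $1$}. This means that the $b_i$ are deterministic, smooth and divergence-free on $[0,1)\times\T^3$, and that only finitely many of them are nonzero on each interval $[0,t]$ with $t<1$. We write $U=(u,\rho)$. All data have zero mean and divergence-free velocity, and these properties are preserved.

\begin{definition}
A maximal strong solution of \eqref{e.B} is a pair $(U,\tau)$, where $0<\tau\le1$ is a stopping time and $U$ is an adapted solution with paths in $C([0,\tau);H^1)\cap L^2_{\rm loc}([0,\tau);H^2)$, such that
\[
\sup_{t<\tau}\|U\|_{H^1}^2+\int_0^\tau\|U\|_{H^2}^2\,dt=\infty\quad\text{almost surely on }\{\tau<1\}.
\]
\end{definition}

Every datum in $H^1$ has a unique maximal strong solution. This is the standard local theory in the triple $H^2\subset H^1\subset L^2$; see \cite{AVvar}. It satisfies, path by path,
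\begin{equation}\label{e.energy}
d\|\rho\|_2^2=-2\|\nabla\rho\|_2^2\,dt,\qquad d\|u\|_2^2=\big(-2\|\nabla u\|_2^2+2\langle\rho e_3,u\rangle\big)dt .
\end{equation}

\begin{theorem}\label{t.blow}
There is an absolute constant $K_0$ with the following property. For every $\epsilon>0$ there is a noise, smooth before time $1$, which satisfies
\[
\sum_i|b_i(t,x)|^2\le K_0\quad\text{on }[0,1)\times\T^3,
\]
vanishes outside a set of times of measure at most $\epsilon$, and is such that the following hold for every smooth datum $(u_0,\rho_0)$.
\begin{enumerate}
\item Almost surely, either
\begin{equation}\label{e.blow}
\limsup_{t\uparrow\tau}\|u(t)\|_p=\infty\qquad\text{for every }p>3,
\end{equation}
or else $\tau=1$ and $\|u(t)\|_2\to0$ as $t\uparrow1$.
\item If $\rho_0=0$ and $u_0\ne0$, then \eqref{e.blow} holds almost surely.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t.holder}
Let $d\ge1$ and let Assumption \ref{a.L} hold. There is $\gamma_0=\gamma_0(d,p,\nu,K)>0$ such that every solution of \eqref{e.L} on $[0,\tau]\times D$ belongs almost surely to $C^{\gamma_0}_{\rm loc}((0,\tau]\times D)$.

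Moreover, for every $m\ge1$ there are $\gamma,q,C>0$, depending only on $m,d,p,\nu,K$, with the following property. If $D=B_3$, $\tau\le2$, $Q=(0,\tau)\times B_3$ and $Q'=[1,\tau]\times B_1$, then
\begin{equation}\label{e.moment}
\big\|\,\|\rho\|_{C^\gamma(Q')}\big\|_{L^m(\Omega)}\le C\,\big\|\,\|\rho\|_{L^q(Q)}+\|h\|_{L^p(Q)}\big\|_{L^{2m}(\Omega)} .
\end{equation}
\end{theorem}

\begin{remark}
The temperature equation in \eqref{e.B} has the form \eqref{e.L} with
\[
a=I+\tfrac12\sum_ib_i\otimes b_i,\qquad S_{jk}=\Delta^{-1}(\partial_ku_j-\partial_ju_k).
\]
The temperature equation of \cite{LLW} corresponds to $a=I$, and their range $p>5$ is our condition $p>d+2$. In both cases, for any bounded super-parabolic noise, $\rho$ is H\"older continuous at positive times up to and including any stopping time before which $u$ is bounded in $L^3$ or in $BMO^{-1}$. In particular, a passive scalar driven by the noise of Theorem \ref{t.blow} is H\"older continuous up to and including $t=1$. Since the coefficients in Theorem \ref{t.holder} may depend on the solution, the theorem also gives the a priori H\"older estimate for quasilinear equations with temperature-dependent conductivity and noise.
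\end{remark}

\begin{remark}
In Theorem \ref{t.blow} the constant $K_0$ is large, and the noise oscillates on finer and finer scales as $t\uparrow1$. By the small data theory of \cite{AVNS}, such a noise cannot be uniformly H\"older continuous in space. We do not decide whether $\tau=1$, and we do not treat the It\^o model of \cite{LLW} in this theorem. The noise is essential to the mechanism, so nothing follows for the deterministic equations.
\end{remark}

\section{H\"older estimates for the linear equation}\label{s.lin}

Constants in this section depend on $d,p,\nu,K$. Set
\[
\beta=1-\frac{d+2}p,\qquad\bar p=\frac{p+d+2}2,\qquad\varkappa=\frac{\bar p}{\bar p-2},\qquad\chi=1+\frac2d,
\]
and note that $\varkappa<\chi$. For $R\le1$, the function $\rho(t_0+R^2t,x_0+Rx)$ solves an equation that again satisfies Assumption \ref{a.L}, with the $L^p$ norm of $h$ multiplied by $R^\beta$. We may also subtract from $\rho$, or multiply it by, an $\cF_{t_0}$-measurable number, and we may condition on an event in $\cF_{t_0}$. Hence the estimates below can be used conditionally on $\cF_{t_0}$ and at every scale.

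\subsection{Estimates at unit scale and their iteration}
We need three estimates. The first and the third are versions of results in \cite{DG15,DG17}, adapted to the drift $S$.

\begin{lemma}\label{l.sup}
Let $q>2$, $1\le m<q$, $0<R'<R\le3$, $s>0$ and $\tau\le2$. A solution on $[0,\tau]\times B_R$ satisfies, with $Q=(0,\tau)\times B_R$,
\[
\Big\|\sup_{[s,\tau]\times B_{R'}}\rho_+\Big\|_{L^m(\Omega)}\le C\,\big\|\,\|\rho_+\|_{L^{q\varkappa}(Q)}+\|h\|_{L^{\bar p}(Q)}\big\|_{L^m(\Omega)},
\]
where $C=C(q,m,R,R',s)$. If $\rho(0)\le0$, one may take $s=0$.
\end{lemma}

\begin{lemma}\label{l.pers}
Let $\rho\le1$ be a solution on $[0,\tau]\times B_2$ with $\rho(0)\le0$, $\tau\le T\le1$ and $\|h\|_{L^p}\le1$. Then for every $N\ge1$,
\[
\PP\Big(\sup_{[0,\tau]\times B_1}\rho>\tfrac13\Big)\le C_NT^N .
\]
\end{lemma}

\begin{lemma}\label{l.decay}
For every $\epsilon>0$ there is $\delta\in(0,1)$ with the following property. If $0\le\rho\le1$ is a solution on $[0,\tau]\times B_2$ with $\tau\le1$ and $\|h\|_{L^p}\le\delta^2$, then
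\[
\PP\Big(\tau=1,\ \osc_{B_1}\rho(1)>1-\delta/2\Big)\le\epsilon .
\]
\end{lemma}

Their proofs are given in Section \ref{s.unit}. We turn to the main step. Let $\rho$ be a solution on $[0,\tau]\times B_1$ with $|\rho|\le1$ and $\|h\|_{L^p}\le1$. Given $\alpha\in(0,\beta]$, $H_*\ge2$ and a dyadic $r\le1/2$, define
\[
H(t,r)=\max\Big\{H_*,\ \max_{r\le R\le1,\ R\text{ dyadic}}R^{-\alpha}\osc_{B_R}\rho(t)\Big\}\quad\text{if }t\le\tau,
\]
and $H(t,r)=0$ if $t>\tau$. Let $O(t,r)$ be the oscillation of $\rho$ on $[t,(t+r^2)\wedge\tau]\times B_r$, with $O(t,r)=0$ if $t>\tau$.

\begin{lemma}\label{l.iter}
For every $N\ge1$ there is $C_N$ with the following property. For every dyadic $\theta\le1/2$ one can choose $\alpha$ and $H_*$ so that, for all $t$ and $r$,
\begin{equation}\label{e.iter}
\E\Big[H(t+r^2,\theta r)^{N/\alpha}+\big(r^{-\alpha}O(t,r)\big)^{N/\alpha}\,\Big|\,\cF_t\Big]\le C_N\,H(t,r)^{N/\alpha}.
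\end{equation}
\end{lemma}

The point is that $C_N$ does not depend on $\theta$.

\begin{proof}
We work on $\{t\le\tau\}$, and all probabilities are conditional on $\cF_t$. Write $H=H(t,r)$ and $I=[t,(t+r^2)\wedge\tau]$. All radii are dyadic, and we require $H_*\ge1/\alpha$.

\emph{Step 1.} We choose $\cF_t$-measurable closed intervals $J_R$, $R\ge r$, of length $HR^\alpha$, with $J_R\subset J_{2R}$. For $R\ge1$ we center $J_R$ at $0$, so that it contains $[-1,1]$. For $R<1$ we choose $J_R\subset J_{2R}$ containing the range of $\rho(t)$ on $B_R$, which is possible by the definition of $H$. Let $\tilde J_R$ be the closed $\alpha HR^\alpha$-neighborhood of $J_R$. Since $1+2\alpha\le8^\alpha$,
\begin{equation}\label{e.len}
|\tilde J_{2R}|\le H(16R)^\alpha .
\end{equation}
Let $G_R$ be the event that $\rho$ takes values in $\tilde J_{2R}$ on $I\times B_{R\wedge1}$. It always occurs if $R\ge1/2$. We claim that
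\begin{equation}\label{e.GR}
\PP(G_{2R}\setminus G_R)\le C_N(r/R)^{2N+2},\qquad r\le R\le1/4 .
\end{equation}
To see this, stop the solution when its values on $B_{2R}$ first leave $\tilde J_{4R}$, and consider
\[
z=\frac{\rho-\max J_{2R}}{3\alpha H(2R)^\alpha}\quad\text{on }B_{2R}.
\]
Then $z(t)\le0$. Also $z\le1$ up to the stopping time, because
\[
\max\tilde J_{4R}-\max J_{2R}\le H(2R)^\alpha\big(2^\alpha-1+\alpha2^\alpha\big)\le3\alpha H(2R)^\alpha .
\]
After rescaling by $R$, the time interval has length at most $(r/R)^2$, and the forcing has norm at most $R^{\beta-\alpha}/(\alpha H)\le1$. Lemma \ref{l.pers} gives $z\le1/3$ on $B_R$, that is, $\rho\le\max\tilde J_{2R}$, outside an event of the required probability. The lower bound is symmetric. On $G_{2R}$ the stopping has no effect, and \eqref{e.GR} follows.

Let $\xi\ge1$ be the smallest dyadic number such that $G_R$ occurs for all $R\ge\xi r$. By \eqref{e.GR},
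\begin{equation}\label{e.xi}
\PP(\xi>s)\le C_Ns^{-2N-2},\qquad\E\,\xi^{2N}\le C_N,
\end{equation}
with constants independent of $\alpha$ and $\theta$. By \eqref{e.len},
\begin{equation}\label{e.large}
\osc_{I\times B_R}\rho\le H(16\xi R)^\alpha,\qquad r\le R\le1 .
\end{equation}
In particular $r^{-\alpha}O(t,r)\le H(16\xi)^\alpha$ and $H(t+r^2,\theta r)\le H(16\xi/\theta)^\alpha$.

\emph{Step 2.} Given $\theta$, use \eqref{e.xi} to fix a dyadic $s\ge2$, depending only on $N$ and $\theta$, with $\PP(\xi>s)\le\theta^{2N}/2$. Let $\delta$ be given by Lemma \ref{l.decay} for $\epsilon=\theta^{2N}/2$. Choose $\alpha$, and then $H_*$, such that
\[
(1-\delta/2)(16s/\theta)^\alpha\le1,\qquad H_*\ge\max(2,1/\alpha,\delta^{-2}).
\]
Stop the solution when its values on $B_{2r}$ first leave $\tilde J_{2sr}$. On $\{\xi\le s\}$ this has no effect. Map $\tilde J_{2sr}$ affinely onto $[0,1]$ and rescale by $r$. The forcing then has norm at most $r^{\beta-\alpha}/H\le\delta^2$. By Lemma \ref{l.decay} and \eqref{e.len}, there is an event $\mathcal N$ with $\PP(\mathcal N)\le\theta^{2N}$, outside of which either $\tau<t+r^2$ or
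\[
\osc_{B_r}\rho(t+r^2)\le(1-\delta/2)H(16sr)^\alpha\le H(\theta r)^\alpha .
\]
Together with \eqref{e.large}, this gives $H(t+r^2,\theta r)\le H(16\xi)^\alpha$ outside $\mathcal N$. Therefore
\[
\E\,H(t+r^2,\theta r)^{N/\alpha}\le16^NH^{N/\alpha}\Big(\E\,\xi^N+\theta^{-N}\PP(\mathcal N)^{1/2}(\E\,\xi^{2N})^{1/2}\Big)\le C_NH^{N/\alpha}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t.holder}}
Let $D=B_3$ and $\tau\le2$. Fix $N>2d+6$ and a dyadic $\theta\le\min(1/2,1/C_N)$, and let $\alpha,H_*$ be given by Lemma \ref{l.iter}. Put
\[
X=\sup_{[1/2,\tau]\times B_2}|\rho|+\|h\|_{L^p(Q)},\qquad Y=\|\rho\|_{C^{\alpha/4}(Q')}.
\]

\emph{Step 1.} We show that
\begin{equation}\label{e.bdd}
\E\big[Y^{N/\alpha};X\le k\big]\le Ck^{N/\alpha}\qquad\text{for all }k>0 .
\end{equation}
By stopping and dividing by $k$, we may assume $X\le1$. Let $r_n=\theta^n/2$, $x_0\in\overline B_1$ and $s\ge5/6$. For $0\le j\le n$ set $t_j=s-\sum_{l=j}^{n-1}r_l^2$, so that $t_0\ge1/2$. Apply \eqref{e.iter}, centered at $x_0$, at $(t_j,r_j)$ for $j=0,\dots,n$. Since $H(t_0,r_0)\le\max(H_*,4)$, we obtain
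\[
\E\Big(\osc_{[s,(s+r_n^2)\wedge\tau]\times B_{r_n}(x_0)}\rho\Big)^{N/\alpha}\le C\,C_N^{\,n}r_n^N\le Cr_n^{N-1}.
\]
For each $n\ge1$ choose $Cr_n^{-d-2}$ cylinders of this form, such that any two points of $[1,2]\times B_1$ at parabolic distance at most $r_n/2$ lie in one of them. Let
\[
\Xi=\sum_{n\ge1}r_n^{-N/2}\sum_{\text{cylinders of level }n}(\osc\rho)^{N/\alpha}.
\]
Then $\E\,\Xi\le C\sum_nr_n^{N/2-d-3}<\infty$. The oscillation on each cylinder of level $n$ is at most $\Xi^{\alpha/N}r_n^{\alpha/2}$. Hence $\rho$ has a continuous representative on $Q'$, and $Y\le C(1+\Xi^{\alpha/N})$. This proves \eqref{e.bdd}.

\emph{Step 2.} By the parabolic Sobolev inequality, every solution lies locally in $L^{2\chi}_{t,x}$. Choose $q>2$ with $q\varkappa\le2\chi$. Apply Lemma \ref{l.sup} to $\pm\rho$, on a ball slightly smaller than $B_3$, up to the time when $\|\rho\|_{L^{2\chi}}+\|h\|_{L^p}$ reaches a given level. It follows that $X<\infty$ almost surely. Then \eqref{e.bdd} with $N=2d+7$ gives $Y<\infty$ almost surely. The first assertion follows by rescaling and a countable covering.

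For \eqref{e.moment}, take also $N>2m$, so that $\mu:=N/\alpha>2m$. By Lemma \ref{l.sup} with a large exponent, $\|X\|_{L^{2m}(\Omega)}$ is bounded by the right side of \eqref{e.moment}. Normalize $\|X\|_{L^{2m}(\Omega)}=1$. H\"older's inequality on $\{X\le1\}$ and on the events $\{2^{j-1}<X\le2^j\}$, together with \eqref{e.bdd}, gives
\[
\E\,Y^m\le C\sum_{j\ge0}2^{jm}\,2^{-2mj(1-m/\mu)}\le C .
\]
This completes the proof.\qed

\subsection{Proofs of Lemmas \ref{l.sup}--\ref{l.decay}}\label{s.unit}
By compensated compactness \cite{CLMS},
\[
\Big|\int S\nabla f\cdot\nabla g\,dx\Big|\le CK\|\nabla f\|_2\|\nabla g\|_2 .
\]
Hence the drift in \eqref{e.L} lies in $L^2_tH^{-1}_{\rm loc}$. It\^o's formula \cite{Kr} therefore applies to $\int\phi^2\Phi(\rho)\,dx$, where $\phi$ is a smooth cut-off and $\Phi\in C^2$ is convex with bounded $\Phi''$. By skew-symmetry and density, $S$ contributes only the term $-\int\Phi'(\rho)S\nabla\rho\cdot\nabla(\phi^2)$.

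Let $k=1+|S|$. By the John--Nirenberg inequality, $\|k\|_{L^{\bar p}((0,2)\times B_3)}\le C$. Suppose that $(\Phi')^2\le\Psi\Phi''$ on the range of $\rho$. The super-parabolic condition and Young's inequality give
\begin{equation}\label{e.basic}
\begin{split}
d\int\phi^2\Phi+\frac\nu2\int\phi^2\Phi''|\nabla\rho|^2\,dt
&\le\int\Big[\partial_t(\phi^2)\Phi+C(\phi^2+|\nabla\phi|^2)k^2\Psi\Big]dt\\
&\quad+C\int\phi^2\Phi''h^2\,dt+dM,
\end{split}
\end{equation}
where $dM=\sum_i\int\phi^2\Phi'\,(b_i\cdot\nabla\rho+g_i)\,dx\,dW^i$.

\begin{proof}[Proof of Lemma \ref{l.sup}]
Let $q_j=q(\chi/\varkappa)^j$. Choose cylinders $Q_j$ decreasing from $Q_0=Q$ to $[s,\tau]\times B_{R'}$. Choose cut-offs $\phi_j$, equal to $1$ on $Q_{j+1}$ and to $0$ outside $Q_j$, with derivatives bounded by $C2^j$. If $\rho(0)\le0$, the $\phi_j$ may be independent of time. Let $Y_j(t)$ be the larger of $\|\rho_+\|_{L^{q_j\varkappa}(Q_j)}$ and $\|h\|_{L^{\bar p}(Q)}$, both taken over times up to $t$.

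Define $\Phi_l$ by $\Phi_l(0)=\Phi_l'(0)=0$ and $\Phi_l''(y)=q_j(q_j-1)(y_+\wedge l)^{q_j-2}$. Then $\Phi_l$ increases to $y_+^{q_j}$ as $l\to\infty$. Since $\Phi_l'\le y_+\Phi_l''$, we may take $\Psi=q_jy_+^{q_j}$. By \eqref{e.basic} and H\"older's inequality with $1/\varkappa+2/\bar p=1$,
\[
Z^l_t:=\int\phi_j^2\Phi_l(\rho(t))+\frac\nu2\int_0^t\!\!\int\phi_j^2\Phi_l''|\nabla\rho|^2+Y_j(t)^{q_j}\le C^{j+1}Y_j(t)^{q_j}+M_t .
\]
We have $q_j\chi=q_{j+1}\varkappa$. The parabolic Sobolev inequality for $\phi_j\rho_+^{q_j/2}$ therefore gives
\[
Y_{j+1}(\tau)^{q_j}\le C^{j+1}\sup_l\sup_{t\le\tau}Z^l_t .
\]
Apply \eqref{e.leng} with $\vartheta_j=m/q_j$ and let $l\to\infty$. We find
\[
\E\,Y_{j+1}(\tau)^m\le\frac{\vartheta_j^{-\vartheta_j}}{1-\vartheta_j}\,C^{(j+1)\vartheta_j}\,\E\,Y_j(\tau)^m .
\]
The product of these factors converges, because $\vartheta_j$ decays geometrically. Fatou's lemma concludes the proof.
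\end{proof}

\begin{proof}[Proof of Lemma \ref{l.pers}]
Let $\mu=1/\bar p-1/p$, so that $\|h\|_{L^{\bar p}}\le CT^\mu$. Take $m=N/\mu$, $q=m+2$, an integer $n\ge\mu q\varkappa$, and radii $2=R_0>\dots>R_n=1$. Let $y_j$ be the $L^m(\Omega)$ norm of the supremum of $\rho_+$ on $[0,\tau]\times B_{R_j}$. Then $y_0\le1$, and Lemma \ref{l.sup} with $s=0$ gives
\[
y_{j+1}\le C_N\big(T^{1/(q\varkappa)}y_j+T^\mu\big).
\]
Hence $y_n\le C_NT^\mu$, and the claim follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.decay}]
Fix $\phi\in C_c^\infty(B_2)$, constant on $B_{3/2}$, with $\int\phi^2=1$ and $\int_{B_{3/2}}\phi^2\ge17/18$. Replacing $\rho$ by $1-\rho$ on an event in $\cF_0$, we may assume that $\{\rho(0)\ge1/2\}$ has measure at least $1/2$ for $\phi^2dx$. Let $L=\log(2/\delta)$ and
\[
w=\log\frac2{\rho+\delta}\in[0,L],\qquad X_t=\int\phi^2w(t),\qquad A_t=\int_0^t\!\!\int\phi^2|\nabla w|^2 .
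\]
Then $X_0\le L/2+\log4$. Inequality \eqref{e.basic} with $\Psi=1$ gives
\[
X_t+\tfrac\nu2A_t\le X_0+C+M_t,\qquad\langle M\rangle_t\le C(A_t+1).
\]
Apply \eqref{e.exp} with $c$ small and $y=L/10$. For large $L$, outside an event of probability $e^{-cL/10}$, we have $X_t+\frac\nu4A_t\le\frac23L$ for all $t\le\tau$.

On this good event, $\{w(t)>3L/4\}$ has measure at most $8/9$ for $\phi^2dx$. So $(w(t)-3L/4)_+$ vanishes on a fixed fraction of $B_{3/2}$. Poincar\'e's inequality yields
\[
\int_0^\tau\!\!\int_{B_{3/2}}(w-3L/4)_+^2\le CA_\tau\le CL .
\]
Where $\rho<\delta$ we have $w\ge7L/8$. Hence $\{\rho<\delta\}$ has measure at most $C/L$ in $(0,\tau)\times B_{3/2}$. Lemma \ref{l.sup}, applied to $1-\rho/\delta$ with $m=1$ and $q=3$, gives
\[
\E\sup_{[1/2,\tau]\times B_1}(1-\rho/\delta)_+\le C\big(L^{-1/(3\varkappa)}+e^{-cL/10}+\delta\big).
\]
The right side tends to $0$ with $\delta$. For small $\delta$ we conclude that $\rho\ge\delta/2$ on $[1/2,\tau]\times B_1$ with probability at least $1-\epsilon$.
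\end{proof}

\section{Concentration for the effective system}\label{s.eff}

For orthogonal unit vectors $\sigma,k\in\R^3$, let $\Pi_k=I-k\otimes k$. Define a symmetric operator on $3\times3$ matrices by
\[
\cA_{\sigma,k}G=(\Pi_kG\sigma)\otimes\sigma,\qquad\text{so that}\qquad\cA_{\sigma,k}G:G=|\Pi_kG\sigma|^2 .
\]
Let $\mathfrak A$ be the closed convex hull of these operators and $0$. Every $\cA\in\mathfrak A$ satisfies $0\le\cA\le I$. In Section \ref{s.blow} we show that multiples of these operators arise as eddy viscosities of transport noises. Here we study the deterministic system
\begin{equation}\label{e.eff}
\partial_tu=\Delta u+\cP\dv(\cA\nabla u)-\cP(u\cdot\nabla u)+\cP f .
\end{equation}

\begin{proposition}\label{p.eff}
There is an absolute constant $\kappa$ with the following property. Given $p>3$ and $n,R,\epsilon,T>0$, there is a measurable $\cA:[0,T]\times\T^3\to\kappa\mathfrak A$ such that \eqref{e.eff} has no weak solution $u\in L^2(0,T;H^1_{\rm sol})$, weakly continuous in $L^2$, with
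\begin{equation}\label{e.hyp}
\|u(0)\|_{W^{2,\infty}}\le R,\quad\|u(0)\|_2\ge\epsilon,\quad\sup_{t\le T}\|u(t)\|_p\le n,\quad\|f\|_{L^\infty_tL^2_x}\le n .
\end{equation}
\end{proposition}

\subsection{An eddy viscosity with a prescribed kernel}

\begin{lemma}\label{l.rigid}
Let $\phi_0\in C_c^\infty(B_1;\R^3)$ be divergence-free and let $\varepsilon>0$. There are a smooth divergence-free $\phi$, supported in $\overline B_1$, with $\|\phi-\phi_0\|_2\le\varepsilon$, and a measurable $\cA_\phi:B_1\to\mathfrak A$, with the following property. For $v\in H^1(B_1;\R^3)$,
\[
\cA_\phi\nabla v=0\text{ a.e.}\quad\Longleftrightarrow\quad v=\lambda\phi+c\text{ for some }\lambda\in\R,\ c\in\R^3 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Call a trace-free matrix $E$ regular if $E$ and $E+E^T$ are invertible. In that case $E+E^T$ is indefinite, and $\Gamma_E=\{\sigma\in\mathbb S^2:\sigma\cdot E\sigma=0\}$ is a nondegenerate conic. For $\sigma\in\Gamma_E$, the unit vector $k(\sigma)=E\sigma/|E\sigma|$ is orthogonal to $\sigma$. Let $\cA_E\in\mathfrak A$ be the average of $\cA_{\sigma,k(\sigma)}$ over $\Gamma_E$ with respect to arc length. It depends continuously on $E$.

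We claim that $\ker\cA_E=\R E$. A matrix $G$ lies in the kernel if and only if $G\sigma$ is parallel to $E\sigma$ for all $\sigma\in\Gamma_E$. In particular $E$ lies in the kernel. If $G$ does, then $\sigma\cdot G\sigma$ vanishes on the conic, so $G+G^T=\lambda(E+E^T)$ for some $\lambda$. Thus $(G-\lambda E)\sigma=w\times\sigma$ for some vector $w$, and $w\times\sigma$ is parallel to $E\sigma$ on $\Gamma_E$. Suppose $w\ne0$. Then $w\cdot E\sigma=0$ for all $\sigma\in\Gamma_E$ not parallel to $w$. These $\sigma$ span $\R^3$, which contradicts the invertibility of $E$. Hence $G=\lambda E$.

\emph{Step 2.} Let $\eta$ be smooth, positive in $B_1$, and zero outside. Put $\phi=\phi_0+\curl(\eta P)$, where $P$ is a vector polynomial of degree at most $2$. For each $x\in B_1$, the $2$-jet of $\eta P$ at $x$ is arbitrary. So the affine map $P\mapsto\nabla\phi(x)$ is onto the eight-dimensional space of trace-free matrices.

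In this space, the matrices of rank at most one form the union of $\{0\}$ and a four-dimensional manifold. The set of pairs $(x,P)$ for which $\nabla\phi(x)$ has rank at most one is therefore a union of two manifolds of codimension at least $4$. Since $x$ has only three components, its projection to the space of polynomials is a null set. The non-regular matrices also form a null set. By Fubini's theorem, for almost every $P$,
\[
\operatorname{rank}\nabla\phi\ge2\text{ everywhere in }B_1,\qquad\nabla\phi\text{ is regular a.e. in }B_1 .
\]
Fix such a $P$, small enough, and put $\cA_\phi(x)=\cA_{\nabla\phi(x)}$.

\emph{Step 3.} By Step 1, $\cA_\phi\nabla\phi=0$. Conversely, let $\cA_\phi\nabla v=0$. Then $\nabla v=\lambda(x)\nabla\phi$ with $\lambda\in L^2_{\rm loc}(B_1)$. Taking the curl of each row gives $\nabla\lambda\times\nabla\phi_i=0$ in distributions, for $i=1,2,3$. Near each point, two of the smooth vectors $\nabla\phi_i$ are linearly independent. Hence $\nabla\lambda=0$.
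\end{proof}

\subsection{The cascade}
Fix $\psi=\zeta(|x|)\,e_3\times x$, with $0\le\zeta\in C_c^\infty((1/2,1))$ and $\|\psi\|_2=1$. Then $\frac12\int x\times\psi\,dx=m_0e_3$ with $m_0>0$. Write $v_\ell=\ell^{-3/2}v(\cdot/\ell)$.

Let $\varepsilon_0>0$ be a small absolute constant, and let $\ell\le1/16$ be chosen below. Take $\phi$ from Lemma \ref{l.rigid} with $\phi_0=\psi+\psi_\ell$ and $\varepsilon=\varepsilon_0$. The fields $\psi,\psi_\ell,\psi_{\ell^2}$ have disjoint supports, and $\psi$ vanishes on $B_{2\ell}$. Hence, uniformly in $\ell$,
\begin{equation}\label{e.phi}
\|\phi\|_2^2=2+O(\varepsilon_0),\quad\langle\phi,\phi_\ell\rangle=1+O(\varepsilon_0),\quad\|\phi\|_{L^2(B_{2\ell})}=1+O(\varepsilon_0).
\end{equation}
Also $\int\phi=0$, and $\mathsf m:=\frac12\int x\times\phi\,dx$ satisfies $|\mathsf m-m_0e_3|\le m_0/10$.

Let $r_0$ be such that $1/(12r_0)$ is an integer. Consider the points
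\[
x_j=12r_0\big(l+(i/3,0,0)\big)\in\T^3,\qquad l\in\mathbb Z^3,\quad i=1,2,3 .
\]
To the point with index $i$ attach a rotation $R_j$ with $R_je_3=e_i$. The balls $B_{2r_0}(x_j)$ are disjoint. For $r\le r_0$ define
\[
\phi_{j,r}(x)=R_j\phi_r\big(R_j^T(x-x_j)\big),\qquad\Lambda_r(v)=\big(\langle v,\phi_{j,r}\rangle\big)_j,
\]
\[
\cO_r(v)^2=\sum_j\inf_{c\in\R^3}\|v-c\|_{L^2(B_{2r}(x_j))}^2 .
\]
We write $|\Lambda_r(v)|$ for the Euclidean norm. By Poincar\'e's inequality, $\cO_r(v)\le C_Pr\|\nabla v\|_2$ with an absolute constant $C_P$. Let $\cA_r$ be equal on $B_r(x_j)$ to the translated, rotated and dilated copy of $\cA_\phi$ that annihilates $\nabla\phi_{j,r}$, and zero outside these balls. It takes values in $\mathfrak A$.

Put $c_0=m_0/100$ and $C_0=\max(2,(1+C_P)/c_0)$. For a parameter $t_0\le1$, let $\mathcal C_r$ be the set of $v\in H^1_{\rm sol}$ such that
\begin{equation}\label{e.cone}
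\cO_r(v)\le C_0|\Lambda_r(v)|,\qquad r\|\nabla v\|_2\le C_0t_0^{-1/2}|\Lambda_r(v)|,\qquad|\Lambda_r(v)|\ge r^{3/2}.
\end{equation}

\begin{lemma}\label{l.entry}
If $r_0$ is small in terms of $R$ and $\epsilon$, then every $v\in H^1_{\rm sol}$ with $\|v\|_{W^{2,\infty}}\le R$ and $\|v\|_2\ge\epsilon$ belongs to $\mathcal C_{r_0}$.
\end{lemma}

\begin{lemma}\label{l.step}
There are absolute constants $\ell,t_0,\kappa$ with the following property. Let $r\le r_0$, with $r_0$ small in terms of $p$ and $n$. Let $u$ solve \eqref{e.eff} on $[0,t_0r^2]$ with $\cA=\kappa\cA_r$, and assume the last two bounds in \eqref{e.hyp}. If $u(0)\in\mathcal C_r$, then
\[
u(t_0r^2)\in\mathcal C_{\ell r},\qquad|\Lambda_{\ell r}(u(t_0r^2))|\ge\tfrac13|\Lambda_r(u(0))| .
\]
\end{lemma}

We first deduce the proposition from these two lemmas.

\begin{proof}[Proof of Proposition \ref{p.eff}]
Choose $r_0$ so small that both lemmas apply and $2r_0^2\le T$. Put $r_m=\ell^mr_0$ and $s_m=t_0\sum_{l<m}r_l^2$. Let $\cA=\kappa\cA_{r_m}$ on $[s_m,s_{m+1})$, and $\cA=0$ afterwards. If a solution satisfies \eqref{e.hyp}, the lemmas give
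\[
|\Lambda_{r_m}(u(s_m))|\ge3^{-m}r_0^{3/2}\qquad\text{for all }m .
\]
On the other hand, $\|\phi_{j,r}\|_{3/2}\le Cr^{1/2}$ and $\|u\|_3\le n$. Hence
\[
|\Lambda_{r_m}(u(s_m))|\le C(r_0)\,n\,\ell^{m/2}\le C(r_0)\,n\,4^{-m}.
\]
These bounds are incompatible for large $m$.
\end{proof}

\subsection{Proofs of Lemmas \ref{l.entry} and \ref{l.step}}

\begin{proof}[Proof of Lemma \ref{l.entry}]
Let $\omega=\curl v$. Since $\phi$ is divergence-free with compact support, the matrix $\int\phi\otimes x\,dx$ is skew-symmetric. Taylor's formula therefore gives
\[
\langle v,\phi_{j,r_0}\rangle=r_0^{5/2}\,\omega(x_j)\cdot R_j\mathsf m+O(Rr_0^{7/2}).
\]
The three vectors $R_j\mathsf m$ in a cell lie within $m_0/10$ of $m_0e_1,m_0e_2,m_0e_3$. Comparing with Riemann sums, we get
\[
r_0^{-1}|\Lambda_{r_0}(v)|\ge12^{-3/2}2^{-1/2}m_0\|\omega\|_2-CRr_0\ge c_0\|\nabla v\|_2
\]
for small $r_0$. Here we used $\|\omega\|_2=\|\nabla v\|_2\ge\epsilon$. All three conditions in \eqref{e.cone} follow.
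\end{proof}

\begin{proof}[Proof of Lemma \ref{l.step}]
Write $u_0=u(0)$, $\lambda=\Lambda_r(u_0)$ and $t_1=t_0r^2$. On the mean-zero divergence-free fields in $L^2$, let $L$ be the self-adjoint operator of the closed form
\[
\mathcal E(v)=\|\nabla v\|_2^2+\kappa\,\mathcal Q(v),\qquad\mathcal Q(v)=\int\cA_r\nabla v:\nabla v\,dx,\qquad v\in H^1_{\rm sol}.
\]
Let $v(t)=e^{-tL}u_0$. The constants will be fixed in the order $\ell,t_0,\kappa$.

\emph{Step 1: a bound independent of $\kappa$.} Let $c_j$ be the mean of $u_0$ on $B_{2r}(x_j)$. Cut off $u_0-c_j$, and correct the divergence with the Bogovskii operator on the annulus. This produces $w\in H^1_{\rm sol}$, equal to $u_0-c_j$ on each $B_r(x_j)$, with
\[
\|w\|_2\le C\cO_r(u_0),\qquad\|\nabla w\|_2\le C\|\nabla u_0\|_2 .
\]
Then $\mathcal Q(u_0-w)=0$. By the spectral theorem,
\[
\mathcal E(e^{-tL}w)\le t^{-1}\|w\|_2^2,\qquad\mathcal E(e^{-tL}(u_0-w))\le\|\nabla(u_0-w)\|_2^2 .
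\]
Using \eqref{e.cone}, we find an absolute constant $C_1\ge1$, independent of $\ell,t_0,\kappa$, such that
\begin{equation}\label{e.En}
r\,\mathcal E\big(v(sr^2)\big)^{1/2}\le C_1C_0\,s^{-1/2}|\lambda|,\qquad0<s\le t_0 .
\end{equation}
We now fix $\ell=\min(1/16,1/(6C_1))$, and with it $\phi$.

\emph{Step 2: the linear flow is almost a projection.} Since $\cA_r\nabla\phi_{j,r}=0$,
\[
\frac d{dt}\langle v,\phi_{j,r}\rangle=-\langle\nabla v,\nabla\phi_{j,r}\rangle .
\]
The supports of the $\phi_{j,r}$ do not overlap, so \eqref{e.En} gives
\begin{equation}\label{e.cons}
|\Lambda_r(v(t_1))-\lambda|\le2C_1C_0\|\nabla\phi\|_2\sqrt{t_0}\,|\lambda|\le\varepsilon_0|\lambda|,
\end{equation}
once $t_0$ is fixed small enough.

By Lemma \ref{l.rigid} and Rellich's theorem, for every $\eta>0$ there is $C_\eta$ such that all $z\in H^1(B_1)$, with mean $\bar z$, satisfy
\[
\Big\|z-\bar z-\frac{\langle z,\phi\rangle}{\|\phi\|_2^2}\phi\Big\|_{L^2(B_1)}\le\eta\|\nabla z\|_{L^2(B_1)}+C_\eta\Big(\int_{B_1}\cA_\phi\nabla z:\nabla z\Big)^{1/2}.
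\]
Indeed, otherwise there is a sequence, bounded in $H^1$, on which the left side equals $1$ and the last integral tends to $0$. Its limit has the form $\lambda'\phi+c$, on which the left side vanishes. We apply this inequality to $v(t_1)$ on each $B_r(x_j)$ and add the squares. By \eqref{e.En}, the total error is at most
\[
(\eta+C_\eta\kappa^{-1/2})\,C_1C_0t_0^{-1/2}|\lambda| .
\]
Fix $\eta$, and then $\kappa$, so that this is at most $\varepsilon_0|\lambda|$. With \eqref{e.cons} and \eqref{e.phi}, we obtain constants $c_j'$ such that
\begin{equation}\label{e.proj}
\Big(\sum_j\big\|v(t_1)-c_j'-\tfrac12\lambda_j\phi_{j,r}\big\|_{L^2(B_r(x_j))}^2\Big)^{1/2}\le C\varepsilon_0|\lambda|,
\end{equation}
where $C$ does not depend on $\varepsilon_0$.

\emph{Step 3: the nonlinear term and the force.} We have $u\cdot\nabla u\in L^2_tH^{-1}$, so Duhamel's formula for $L$ holds. Let $1/s=1/2+1/p$, and let $s'$ be the conjugate exponent. By the Gagliardo--Nirenberg inequality, $e^{-tL}$ maps $L^2$ to $L^{s'}$ with norm at most $Ct^{-3/(2p)}$. By duality and \eqref{e.hyp},
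\[
\|\nabla e^{-tL}\cP(u\cdot\nabla u)\|_2\le Cn\,t^{-\vartheta}\|\nabla u\|_2,\qquad\vartheta=\frac12+\frac3{2p}<1 .
\]
Thus the integrable function $y(t)=\|\nabla u(t)\|_2$ satisfies
\[
\|\nabla(u-v)(t)\|_2\le Cn\sqrt t+Cn\int_0^t(t-t')^{-\vartheta}y(t')\,dt' .
\]
Also $\|\nabla v(t)\|_2\le(1+\kappa)^{1/2}y(0)$. If $nr^{1-3/p}$ is small, the singular Gronwall inequality gives $y\le C(y(0)+nr)$ on $[0,t_1]$. Using \eqref{e.cone} once more,
\begin{equation}\label{e.nl}
r\|\nabla(u-v)(t_1)\|_2\le Cn\big(r^{1-3/p}+r^{1/2}\big)|\lambda|\le\varepsilon_0|\lambda|
\end{equation}
for small $r_0$.

\emph{Step 4: conclusion.} By \eqref{e.nl} and Poincar\'e's inequality, \eqref{e.proj} holds with $u(t_1)$ in place of $v(t_1)$. From \eqref{e.phi} we get
\[
\big|\Lambda_{\ell r}(u(t_1))-\tfrac12\lambda\big|\le C\varepsilon_0|\lambda|,\qquad\cO_{\ell r}(u(t_1))\le\big(\tfrac12+C\varepsilon_0\big)|\lambda| ,
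\]
where $C$ is absolute and independent of $\varepsilon_0$. For $\varepsilon_0$ small, $|\Lambda_{\ell r}(u(t_1))|\ge|\lambda|/3$ and $\cO_{\ell r}(u(t_1))\le2|\lambda|/3$. This gives the first condition in \eqref{e.cone} at scale $\ell r$. The third follows from $\ell^{3/2}\le1/3$. For the second, \eqref{e.En} and \eqref{e.nl} give
\[
\ell r\|\nabla u(t_1)\|_2\le2\ell C_1C_0t_0^{-1/2}|\lambda|\le\tfrac13C_0t_0^{-1/2}|\lambda| .\qedhere
\]
\end{proof}

\section{Blow-up with bounded noise}\label{s.blow}

We take $K_0=3\kappa$, with $\kappa$ from Proposition \ref{p.eff}. The theorem follows from the next two results.

\begin{proposition}\label{p.noise}
Given $p>3$, $n\ge1$, $R,\epsilon>0$ and $T\in(0,1)$, there is a finite family of smooth divergence-free fields $b_i$, compactly supported in $(0,T)\times\T^3$, with $\sum_i|b_i|^2\le K_0$, such that the following holds. For every strong solution of \eqref{e.B}, on any stochastic basis and with any $\cF_0$-measurable datum, the event
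\[
\Big\{\tau>T,\ \|u(0)\|_{W^{2,\infty}}\le R,\ \|u(0)\|_2\ge\epsilon,\ \|\rho(0)\|_2\le n,\ \sup_{t\le T}\|u(t)\|_p\le n\Big\}
\]
has probability at most $2^{-n}$.
\end{proposition}

\begin{lemma}\label{l.apriori}
Fix a noise that is smooth before time $1$, and let $t'<1$, $p\in(3,6]$ and $n\ge1$. Let $\varsigma$ be the minimum of $t'$, $\tau$, and the first time at which $\|u\|_p>n$.
\begin{enumerate}
\item Almost surely, $\sup_{t<\varsigma}\|U\|_{H^1}^2+\int_0^\varsigma\|U\|_{H^2}^2\,dt<\infty$.
\item There is $\epsilon>0$, depending only on $p$, $n$ and the noise on $[0,t']$, with the following property. If $\rho_0=0$, $\|u_0\|_{H^1}\le n$ and $\|u_0\|_2\ge1/n$, then
\[
\PP\Big(\inf_{t<\varsigma}\|u(t)\|_2<\epsilon\Big)\le2^{-n}.
\]
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{t.blow}}
We may assume $\epsilon\le1$. Put $s_n=1-2^{-n}$, $t_n=(s_n+s_{n+1})/2$ and $p_n=3+1/n$ for $n\ge1$. The noise will vanish on $[0,s_1]$ and on every $[s_n,t_n]$.

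On $[s_n,t_n]$ the system is therefore deterministic. Suppose that $\|u\|_{p_n}\le n$ and $\|\rho\|_2\le n$ on this interval. Then \eqref{e.energy}, the Serrin estimate in $H^1$, and parabolic smoothing give
\[
\|u(t_n)\|_{W^{2,\infty}}\le R_n,
\]
with $R_n$ depending only on $n$.

Assume that the noise has been defined on $[0,t_n]$. Let $\epsilon_n\le1/n$ be given by Lemma \ref{l.apriori}(2) for $t'=t_n$ and $p=p_n$. On $[t_n,s_{n+1}]$ we use the time translate of the noise of Proposition \ref{p.noise} for the parameters $p_n,n,R_n,\epsilon_n$ and $T=\epsilon2^{-n-2}$, extended by zero. This defines a noise that is smooth before time $1$, is bounded as stated, and vanishes outside a set of times of measure at most $\epsilon$.

Fix a smooth datum, and let
\[
E_n=\Big\{\tau>s_{n+1},\ \sup_{t\le s_{n+1}}\|u(t)\|_{p_n}\le n\Big\}.
\]
For $n\ge\|\rho_0\|_2$, Proposition \ref{p.noise} and \eqref{e.energy} give
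\begin{equation}\label{e.BC}
\PP\big(E_n\cap\{\|u(t_n)\|_2\ge\epsilon_n\}\big)\le2^{-n}.
\end{equation}

Consider the event on which \eqref{e.blow} fails. There $\sup_{t<\tau}\|u(t)\|_p<\infty$ for some rational $p\in(3,6]$. By Lemma \ref{l.apriori}(1) and maximality, $\tau=1$ almost surely on this event. So $E_n$ occurs for all large $n$. By \eqref{e.BC} and the Borel--Cantelli lemma, $\|u(t_n)\|_2<\epsilon_n$ for all large $n$. By \eqref{e.energy}, $\|u(t)\|_2$ has a limit as $t\uparrow1$, and this limit must be zero. This proves (1).

If $\rho_0=0$ and $u_0\ne0$, Lemma \ref{l.apriori}(2) also gives $\PP(E_n\cap\{\|u(t_n)\|_2<\epsilon_n\})\le2^{-n}$ for large $n$. Hence $\sum_n\PP(E_n)<\infty$, and the event on which \eqref{e.blow} fails has probability zero. This proves (2).\qed

\subsection{Proofs of Proposition \ref{p.noise} and Lemma \ref{l.apriori}}
Let $\mathcal D$ be the real trigonometric basis of the mean-zero divergence-free fields. The first step below is a localized form of the computation of the It\^o corrector in \cite{FL}.

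\begin{proof}[Proof of Proposition \ref{p.noise}]
Let $\cA$ be given by Proposition \ref{p.eff}.

\emph{Step 1: the noise.} We construct finite families $(b_i^N)_i$ of smooth divergence-free fields, compactly supported in $(0,T)\times\T^3$, with $\sum_i|b_i^N|^2\le3\kappa$, such that for every $\varphi\in\mathcal D$, as $N\to\infty$,
\begin{gather}
\sup_t\sum_i\|b_i^N\cdot\nabla\varphi\|_{H^{-1}}^2\to0,\label{e.a}\\
\frac12\sum_i\cP(b_i^N\cdot\nabla\varphi)\otimes b_i^N\to\cA\nabla\varphi\quad\text{in }L^2_{t,x}.\label{e.b}
\end{gather}

Suppose first that $\cA=\sum_j\chi_j^2\cA_{\sigma_j,k_j}$ is a finite sum. Here the $\chi_j(t,x)$ are smooth and compactly supported in time, $\sum_j\chi_j^2\le\kappa$, and $k_j=\xi_j/|\xi_j|$ with $\xi_j\in\mathbb Z^3$. We use the real and imaginary parts of
\[
\frac{\sqrt2}{2\pi\mathrm iN|\xi_j|}\curl\Big(\chi_j\,(\sigma_j\times k_j)\,e^{2\pi\mathrm iN\xi_j\cdot x}\Big)=\sqrt2\,\chi_j\sigma_j\,e^{2\pi\mathrm iN\xi_j\cdot x}+O(1/N).
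\]
The bound on the intensity holds for large $N$, and \eqref{e.a} follows from the oscillation. For smooth $z$,
\[
\cP\big(ze^{2\pi\mathrm iN\xi_j\cdot x}\big)=\Pi_{k_j}z\;e^{2\pi\mathrm iN\xi_j\cdot x}+O(1/N)\quad\text{in }L^2 .
\]
Since $\cos^2+\sin^2=1$, the $j$-th pair of fields contributes $\chi_j^2\cA_{\sigma_j,k_j}\nabla\varphi+O(1/N)$ to the left side of \eqref{e.b}. This proves \eqref{e.b} in this case.

A general measurable $\cA$ with values in $\kappa\mathfrak A$ is an $L^2_{t,x}$ limit of such sums. Indeed, approximate it by a simple function whose values are finite combinations with rational directions $k_j$. Then replace the indicator functions by squares of smooth cut-offs with disjoint supports. A diagonal sequence satisfies \eqref{e.a} and \eqref{e.b}.

\emph{Step 2: the limit.} Suppose that none of these families has the required property. Then for each $N$ there is a solution $U^N$, driven by $(b_i^N)_i$, for which the event in the statement has probability greater than $2^{-n}$. On the event where the bounds on the datum hold, \eqref{e.energy} gives a deterministic bound
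\begin{equation}\label{e.det}
\sup_{t<T\wedge\tau}\|U^N\|_2^2+\int_0^{T\wedge\tau}\|\nabla u^N\|_2^2\,dt\le C .
\end{equation}
For $\varphi\in\mathcal D$, the It\^o form of the velocity equation is
\begin{equation}\label{e.weak}
\begin{split}
\langle u^N(t),\varphi\rangle=\langle u^N(0),\varphi\rangle&-\int_0^t\Big\langle\nabla u^N,\ \nabla\varphi+\frac12\sum_i\cP(b_i^N\cdot\nabla\varphi)\otimes b_i^N\Big\rangle ds\\
&+\int_0^t\big(\langle u^N\otimes u^N,\nabla\varphi\rangle+\langle\rho^Ne_3,\varphi\rangle\big)ds+M^N_\varphi(t),
\end{split}
\end{equation}
where
\[
M^N_\varphi(t)=-\sum_i\int_0^t\langle u^N,b_i^N\cdot\nabla\varphi\rangle\,dW^i .
\]
By \eqref{e.a}, \eqref{e.det} and Doob's inequality, $\sup_{t<T\wedge\tau}|M^N_\varphi|$ tends to zero in probability on that event.

The events in the statement have probability bounded below, and $\mathcal D$ is countable. We can therefore choose a sample point $\omega_N$ in the $N$-th event such that \eqref{e.det} and \eqref{e.weak} hold at $\omega_N$, and $M^N_\varphi(\omega_N)\to0$ uniformly on $[0,T]$ for every $\varphi\in\mathcal D$.

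We now have a sequence of deterministic functions. The time integrands in \eqref{e.weak} are bounded in $L^2(0,T)$. So, along a subsequence, $\langle u^N,\varphi\rangle$ converges uniformly for each $\varphi$. With \eqref{e.det}, it follows that $u^N\to u$ weakly in $L^2_tH^1$, strongly in $L^2_{t,x}$, and weakly in $L^2$ uniformly in time. We may also assume that $u^N(0)$ converges in $C^1$ and that $\rho^Ne_3\to f$ weakly-$*$ in $L^\infty_tL^2$.

By \eqref{e.b} and the symmetry of $\cA$, we can pass to the limit in \eqref{e.weak}. The limit $u$ solves \eqref{e.eff} and satisfies \eqref{e.hyp}. This contradicts Proposition \ref{p.eff}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.apriori}]
Let $\mathcal B_i=\cP(b_i\cdot\nabla)\cP$ on the velocity, and $\mathcal B_i=b_i\cdot\nabla$ on the temperature. These operators are skew-symmetric. In It\^o's formula for $\|\nabla U\|_2^2$, the noise contributes the drift
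\[
\sum_i\Big(\langle\nabla\mathcal B_i^2U,\nabla U\rangle+\|\nabla\mathcal B_iU\|_2^2\Big)=\frac12\sum_i\big\langle[[-\Delta,\mathcal B_i],\mathcal B_i]U,U\big\rangle .
\]
On the velocity, the principal symbols of $\mathcal B_i$ and $[-\Delta,\mathcal B_i]$ are scalar multiples of the symbol of $\cP$. On the temperature they are scalar. In both cases they commute, so the double commutator has order two. The drift is therefore bounded by $C\|\nabla U\|_2^2$ on $[0,t']$. Moreover,
\[
|\langle u\cdot\nabla U,\Delta U\rangle|\le C\|u\|_p\|\nabla U\|_2^{1-3/p}\|\Delta U\|_2^{1+3/p}.
\]
Hence, before time $\varsigma$,
\[
d\|\nabla U\|_2^2+\|\Delta U\|_2^2\,dt\le C\|\nabla U\|_2^2\,dt+dM,
\]
with a local martingale $M$. Multiply by $e^{-Ct}$ and use the maximal inequality for nonnegative local supermartingales. The quantity in (1) is then finite almost surely, and it is bounded in probability uniformly over $\|U_0\|_{H^1}\le n$. The same holds for $\int_0^\varsigma\|u\|_\infty^2\,dt$.

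For (2) we use the logarithmic convexity argument of \cite{BT}. Let $\rho=0$, and put $Z=\|\nabla u\|_2^2/\|u\|_2^2$ as long as $u\ne0$. By \eqref{e.energy},
\[
d\log\|u\|_2^2=-2Z\,dt .
\]
Since $\langle u\cdot\nabla u,u\rangle=0$, It\^o's formula gives, with a local martingale $M'$,
\begin{align*}
dZ&\le\frac{-2\|\Delta u+Zu\|_2^2+2\langle\Delta u+Zu,u\cdot\nabla u\rangle}{\|u\|_2^2}\,dt+CZ\,dt+dM'\\
&\le(C+\|u\|_\infty^2)Z\,dt+dM'.
\end{align*}
Thus $Z\exp(-\int_0^t(C+\|u\|_\infty^2)\,ds)$ is a nonnegative local supermartingale, with initial value at most $n^4$. Combined with the bound on $\int_0^\varsigma\|u\|_\infty^2\,dt$, this gives a constant $C'$ such that $Z\le C'$ with probability at least $1-2^{-n}$. On that event $u$ does not reach $0$, and $\|u(t)\|_2\ge e^{-C'}/n$ for all $t<\varsigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A26} A. Agresti. On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140, 2026.

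\bibitem{ABL} A. Agresti, F. Butori, and E. Luongo. Global smooth solutions by high mode Lie-transport noise for logarithmically hyperdissipative Navier--Stokes equations. arXiv:2606.28575, 2026.

\bibitem{ASV} A. Agresti, M. Sauerbrey, and M. Veraar. A stochastic flow approach to De Giorgi--Nash--Moser estimates for SPDEs with smooth transport noise. Preprint, 2025.

\bibitem{AVvar} A. Agresti and M. Veraar. The critical variational setting for stochastic evolution equations. \emph{Probab. Theory Related Fields}, 188, 2024.

\bibitem{AVNS} A. Agresti and M. Veraar. Stochastic Navier--Stokes equations for turbulent flows in critical spaces. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem{AVs} A. Agresti and M. Veraar. Nonlinear SPDEs and maximal regularity: an extended survey. arXiv:2501.18561, 2025.

\bibitem{AX} M. S. Ayd{\i}n and F. Xu. The Navier--Stokes equations with transport noise in critical $H^{1/2}$ space. arXiv:2511.04138, 2025.

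\bibitem{BT} C. Bardos and L. Tartar. Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines. \emph{Arch. Rational Mech. Anal.}, 50, 1973.

\bibitem{CV} L. Caffarelli and A. Vasseur. Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation. \emph{Ann. of Math.}, 171, 2010.

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer, and S. Semmes. Compensated compactness and Hardy spaces. \emph{J. Math. Pures Appl.}, 72, 1993.

\bibitem{DG15} K. Dareiotis and M. Gerencs\'er. On the boundedness of solutions of SPDEs. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 3, 2015.

\bibitem{DG17} K. Dareiotis and M. Gerencs\'er. Local $L_\infty$-estimates, weak Harnack inequality, and stochastic continuity of solutions of SPDEs. \emph{J. Differential Equations}, 262, 2017.

\bibitem{DdMH} A. Debussche, S. de Moor, and M. Hofmanov\'a. A regularity result for quasilinear stochastic partial differential equations of parabolic type. \emph{SIAM J. Math. Anal.}, 47, 2015.

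\bibitem{DeG57} E. De Giorgi. Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari. \emph{Mem. Accad. Sci. Torino}, 3, 1957.

\bibitem{DeG68} E. De Giorgi. Un esempio di estremali discontinue per un problema variazionale di tipo ellittico. \emph{Boll. Un. Mat. Ital.}, 1, 1968.

\bibitem{FL} F. Flandoli and D. Luo. High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields}, 180, 2021.

\bibitem{FV} S. Friedlander and V. Vicol. Global well-posedness for an advection-diffusion equation arising in magneto-geostrophic dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28, 2011.

\bibitem{Gal} L. Galeati. On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 8, 2020.

\bibitem{GS} S. Geiss and M. Scheutzow. Sharpness of Lenglart's domination inequality and a sharp monotone version. \emph{Electron. Commun. Probab.}, 26, 2021.

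\bibitem{HWW} E. P. Hsu, Y. Wang, and Z. Wang. Stochastic De Giorgi iteration and regularity of stochastic partial differential equations. \emph{Ann. Probab.}, 45, 2017.

\bibitem{Kr} N. V. Krylov. A relatively short proof of It\^o's formula for SPDEs and its applications. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 1, 2013.

\bibitem{LLW} Q. Lin, R. Liu, and W. Wang. Global existence for the stochastic Boussinesq equations with transport noise and small rough data. arXiv:2303.09768, 2023.

\bibitem{MR} R. Mikulevicius and B. L. Rozovskii. Stochastic Navier--Stokes equations for turbulent flows. \emph{SIAM J. Math. Anal.}, 35, 2004.

\bibitem{Mooney} C. Mooney. Finite time blowup for parabolic systems in two dimensions. \emph{Arch. Ration. Mech. Anal.}, 223, 2017.

\bibitem{Moser} J. Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.}, 17, 1964.

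\bibitem{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.}, 80, 1958.

\bibitem{SSSZ} G. Seregin, L. Silvestre, V. \v Sver\'ak, and A. Zlato\v s. On divergence-free drifts. \emph{J. Differential Equations}, 252, 2012.

\bibitem{Sil} L. Silvestre. H\"older estimates for solutions of integro-differential equations like the fractional Laplace. \emph{Indiana Univ. Math. J.}, 55, 2006.

\end{thebibliography}

\end{document}
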